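\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vc}[1]{\mathbf{#1}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Rev}{\mathrm{Rev}}

\title{On the Exact Efficiency of the Generalized Second Price Auction under Uncertainty}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The generalized second price auction (GSP) is the classical mechanism for selling advertising slots on a search page. It is not truthful, and advertisers bid without knowing their competitors' values or the quality factors that determine the ranking. A line of work begun by Paes Leme and Tardos (2010) asks how much welfare is lost as a result. When values and quality factors may be correlated and bidders do not overbid, it places the Bayesian price of anarchy between $1.259$ and $2.927$.

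We close this gap. Our main result is that the Bayesian price of anarchy of GSP is exactly $e/(e-1)\approx 1.582$. The lower bound is approached by pure equilibria under every tie-breaking rule. It holds even if only the values, or only the quality factors, are uncertain.

The upper bound extends to correlated equilibria, to polymatroid constraints, and to every payment rule that charges between zero and the bid. It also has a version that allows bounded overbidding. For coarse correlated equilibria of GSP, which describe no-regret learning, we prove a bound of $1.836$. The previous bounds were $2.927$ under uncertainty and $2.310$ under full information.
\end{abstract}

\section{Introduction}

The sale of advertising slots is one of the main applications of auction theory. In the generalized second price auction, each advertiser submits a bid per click. The platform multiplies each bid by a quality factor and fills the slots in decreasing order of the resulting scores. For each click, an advertiser pays the smallest bid that would have kept her position. Edelman, Ostrovsky and Schwarz \cite{EOS07} and Varian \cite{Var07} showed that, although GSP is not truthful, it has an efficient equilibrium when all values are commonly known.

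Full information is a strong assumption in this market. Quality factors and competitors change from one query to the next, and a single bid has to serve for many queries. Under such uncertainty an efficient equilibrium may fail to exist, as Gomes and Sweeney \cite{GS14} showed. One therefore asks for the \emph{price of anarchy}, the worst ratio between the expected optimal welfare and the expected welfare of an equilibrium. It is standard to assume that nobody bids above her value, since doing so is weakly dominated in GSP.

Paes Leme and Tardos \cite{PT10} gave the first constant bound for Bayes-Nash equilibria, namely $8$ for independent values. Lucier and Paes Leme \cite{LPL11} improved it to $2e/(e-1)\approx 3.164$ and allowed correlated values. Caragiannis, Kaklamanis, Kanellopoulos and Kyropoulou \cite{CKKK11} obtained $3.037$ for Bayes-Nash equilibria. Under full information they obtained $2.310$ for coarse correlated equilibria and $1.282$ for pure equilibria. The joint paper of these authors \cite{CKK15} proves a bound of $2.927$ for correlated values and quality factors, which also covers no-regret learning. To our knowledge these are the best upper bounds to date. The lower bound in this line of work is $1.259$, and it comes from a full information example with three bidders. The exact price of anarchy under uncertainty has remained open.

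\paragraph{Our results}
We work in the model of \cite{CKK15} and show that the Bayesian price of anarchy of GSP is exactly $e/(e-1)$. Thus every Bayes-Nash equilibrium without overbidding obtains a $1-1/e$ fraction of the optimal welfare, and no larger fraction can be guaranteed.

The upper bound builds on the argument that Babaioff, Lucier, Nisan and Paes Leme \cite{BLNP14} used for the Walrasian mechanism. They let each agent deviate to a shaded copy of her valuation. The deviation earns her a fraction of her optimal value, less the externality of her optimal bundle on the other bids. By submodularity these externalities sum to at most the declared welfare, which is at most the true welfare if nobody overbids. This accounting uses the equilibrium welfare twice: once to bound the utilities and once to bound the bids.

We refine the argument so that each allocated click is used once. First, a bidder deviates only \emph{upward} from her equilibrium bid. She then keeps the clicks she has, and imposes an externality only for the clicks she lacks. Second, we show that these externalities can be charged entirely to the clicks that other bidders hold \emph{in excess} of their optimal allocation (Lemma \ref{lem:ext}). The proof uses only submodularity and the fact that payments lie between zero and the bid. It therefore covers polymatroid environments and other payment rules. If bids may exceed values by a factor of $1+\gamma$, the bound becomes $(1+\gamma)/(1-e^{-(1+\gamma)})$.

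For the lower bound we make GSP behave like a first price auction. A small group of bidders submits a dense ladder of bids, so any other winner pays nearly her own bid. Slightly increasing click-through rates keep this group in equilibrium, and its share of the welfare is negligible.

Upward deviations depend on the bidder's current bid, so they do not apply to coarse correlated equilibria. For these we give a separate argument based on the GSP payment rule, which yields a bound of $1.836$. We do not claim that this bound is tight.

\paragraph{Other related work}
Our proofs belong to the smoothness approach of Roughgarden \cite{Rou15} and Syrgkanis and Tardos \cite{ST13}. A random bid with density proportional to $1/(v-b)$ is used in \cite{LPL11,ST13}. The framework of \cite{ST13} already permits deviations that depend on the current action. Upward deviations are central to the study of first price auctions by Bergemann, Brooks and Morris \cite{BBM17}.

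The constant $e/(e-1)$ is a known upper bound for pay-your-bid auctions, including matroid and position environments \cite{ST13,HHT14}. Those proofs charge bids to revenue, and this step fails in GSP, where a winner may pay far less than her bid. Syrgkanis \cite{Syr14} showed that the constant is tight for a single-item first price auction with correlated values, and our lower bound uses his value distribution. For independent values, Jin and Lu \cite{JL23} showed that the tight guarantee of that auction is $1-1/e^2$. D\"utting, Li, Paes Leme, Spendlove and Teng \cite{DLP26} recently proved a tight bound of $2$ for GSP in a model with autobidders, whose objectives differ from the quasi-linear utilities studied here.

\section{Preliminaries}

\paragraph{Notation}
Bold letters denote vectors indexed by the bidders $[n]$. We write $x(S)=\sum_{i\in S}x_i$ and $a^+=\max\{a,0\}$. For a set function $f$, we write $f(i\mid S)=f(S\cup\{i\})-f(S)$. An integral whose lower limit exceeds its upper limit is taken to be zero.

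\paragraph{Position auctions}
There are $n$ slots with click-through rates $\alpha_1\ge\dots\ge\alpha_n\ge 0$, and we set $\alpha_{n+1}=0$. Bidder $i$ has a value per click $v_i\ge0$ and a quality factor $q_i\ge0$. In slot $j$ she receives $\alpha_jq_i$ clicks. If she bids $b_i\ge0$, her \emph{effective value} and her \emph{score} are
\[
V_i=q_iv_i \qquad\text{and}\qquad B_i=q_ib_i .
\]
Bidders are assigned to slots in decreasing order of score, with ties broken by an arbitrary rule. Let $x_i$ be the rate of the slot of bidder $i$ and let $\pi_i$ be her total payment. Her utility is $u_i=x_iV_i-\pi_i$. The welfare is $\SW=\sum_i x_iV_i$, and $\OPT$ is the largest welfare of any assignment.

Let $T_1\ge\dots\ge T_n$ be the sorted scores, and set $T_{n+1}=0$. In GSP the \emph{price} of slot $j$ is $T_{j+1}$, meaning that its occupant pays $\pi_i=\alpha_jT_{j+1}$.

\paragraph{Equilibria and price of anarchy}
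The pair $(\vc v,\vc q)$ is drawn from an arbitrary joint distribution with $\E[\OPT]<\infty$. Bidder $i$ observes only $v_i$ before bidding. A \emph{Bayes-Nash equilibrium} is a profile of possibly randomized maps from values to bids, each of which maximizes its owner's expected utility against the others.

More generally, consider a joint distribution of $(\vc v,\vc q,\vc b)$. It is a \emph{correlated equilibrium} if no bidder gains in expectation by replacing $b_i$ with a function of $(v_i,b_i)$. It is a \emph{coarse correlated equilibrium} if no bidder gains by replacing $b_i$ with a function of $v_i$. By averaging, randomized replacements do not help either. Every Bayes-Nash equilibrium induces a correlated equilibrium, and every correlated equilibrium is a coarse one.

The price of anarchy of a class of equilibria is the supremum of $\E[\OPT]/\E[\SW]$ over all instances and all equilibria in the class.

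\paragraph{Overbidding}
Bids have \emph{overbidding factor} $\gamma\ge0$ if $b_i\le(1+\gamma)v_i$ always holds for every $i$. Unless stated otherwise we take $\gamma=0$, as in \cite{PT10,LPL11,CKKK11,CKK15}. In GSP this excludes only weakly dominated bids. Indeed, if overbidding wins a higher slot than the bid $v_i$ would, then the price of that slot is at least $V_i$.

\paragraph{Greedy mechanisms}
Our main upper bound holds in a wider setting. Let $f:2^{[n]}\to\mathbb R_+$ be monotone and submodular, with $f(\emptyset)=0$. A vector $\vc x\ge\vc 0$ is \emph{feasible} if $x(S)\le f(S)$ for all $S$, and $\OPT$ is the maximum of $\sum_i x_iV_i$ over feasible vectors. A \emph{greedy mechanism} ranks the bidders by score and sets $x_i=f(i\mid P_i)$, where $P_i$ is the set of bidders ranked above $i$. It may use any payments that satisfy
\begin{equation}\label{eq:pay}
0\le\pi_i\le x_iB_i .
\end{equation}
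This is a single-parameter version of the declared welfare maximizers of \cite{BLNP14}. A position auction is the case $f(S)=\alpha_1+\dots+\alpha_{|S|}$. The GSP, VCG and pay-your-bid payment rules all satisfy \eqref{eq:pay}.

The following fact about GSP will be used to verify equilibria.

\begin{observation}\label{obs:price}
If one bidder changes her bid and lands in slot $j$, she faces a price that is at least the price of slot $j$ before the change.
\end{observation}

Her new price is the $j$-th highest score among the other bidders, and this is at least $T_{j+1}$.

\section{Existence of Inefficient Equilibria}

We first show that GSP can lose a $1/e$ fraction of the optimal welfare. Let $\xi$ be the random variable on $[0,1-1/e]$ with
\begin{equation}\label{eq:xi}
\Pr[\xi\le s]=\frac{1}{e(1-s)} \qquad\text{for } 0\le s\le 1-1/e .
\end{equation}
It has an atom of mass $1/e$ at zero, and $\E[\xi]=\int_0^{1-1/e}\Pr[\xi>s]\,ds=1-2/e$.

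\begin{example}[First price auction \cite{Syr14}]
One item is sold by first price auction. A strong bidder has value $1$, bids $0$ and wins ties. Two weak bidders share the value $\xi$ and bid it. By \eqref{eq:xi}, no bid gives the strong bidder utility above $1/e$, so this is an equilibrium. Its welfare is $1/e+\E[\xi]=1-1/e$, while the optimum is $1$.
\end{example}

Copying this example across many equal slots does not give an equilibrium of GSP, because a strong bidder could bid her value and pay only $\xi$. We prevent this by adding bidders whose bids fill the range above $\xi$.

\begin{theorem}\label{thm:lower}
For every $\epsilon>0$ and every tie-breaking rule, there is a GSP instance with a pure Bayes-Nash equilibrium without overbidding in which
\[
\E[\SW]\le(1-1/e+\epsilon)\,\E[\OPT].
\]
The instance can be chosen with all quality factors equal to $1$. Alternatively, it can be chosen with deterministic values.
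\end{theorem}

\begin{proof}
Fix $0<\delta\le 1/12$ and a positive integer $k$. Let $r_t=(1+\delta)^t$, let $L$ be the least integer with $r_L\ge1/\delta$, and let $w=2/\delta^2$. Then $r_L\le\delta w$ and $r_{L+1}\le w$.

\emph{Slots}: There are $k$ \emph{regular} slots, numbered $j=1,\dots,k$ from the bottom. Above them are $L+1$ \emph{premium} slots, numbered $t=0,\dots,L$ from the bottom. Their respective rates are
\[
\frac{1}{1-\delta(j-1)/k}
\qquad\text{and}\qquad
a_t=\frac1{1-\delta}\cdot\frac{w-1}{w-r_t}.
\]
All remaining slots have rate zero. The positive rates increase from bottom to top. They lie between $1$ and $(1-\delta)^{-2}\le1+3\delta$, and every regular rate is at most $a_0=1/(1-\delta)$. Scaling all rates by a common factor changes nothing, so it does not matter that they exceed $1$.

\emph{Bidders}: Draw $\xi$ from \eqref{eq:xi}. If $\xi=0$, call the state \emph{quiet} and put $\theta=\delta$. Otherwise call it \emph{busy} and put $\theta=\xi+4\delta$. In both cases $\delta\le\theta<1$. The bidders have the following effective values and scores.
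\begin{itemize}
\item \emph{Strong} bidder $j\in\{1,\dots,k\}$ has effective value $1$ and score $\delta j/k$.
\item Each of $k+1$ \emph{weak} bidders has score equal to her effective value. This value is $\theta$ in busy states and $0$ in the quiet state.
\item \emph{Ladder} bidder $t\in\{0,\dots,L\}$ has effective value $w\theta$ and score $r_{t+1}\theta$.
\end{itemize}
Each score is a fixed fraction, at most $1$, of the bidder's effective value. So with all quality factors equal to $1$, these scores come from pure strategies without overbidding.

For the version with deterministic values, give the strong and weak bidders value $1$ and the ladder bidders value $w$. Let each quality factor be the ratio of the effective value to this value. The bids are then constants. In both versions a strong bidder has value $1$ and quality factor $1$ in every state.

\emph{Outcome}: Ladder bidder $t$ always gets premium slot $t$ at price $r_t\theta$, so her utility is
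\[
a_t(w-r_t)\theta=a_0(w-1)\theta .
\]
In busy states, $k$ weak bidders get the regular slots at price $\theta$. In the quiet state, strong bidder $j$ gets regular slot $j$ at price $\delta(j-1)/k$, and her utility is $1$. Hence weak bidders have utility $0$, and each strong bidder has expected utility $1/e$.

\emph{Weak and ladder bidders}: We show that these bidders cannot gain in any state. By Observation~\ref{obs:price}, it suffices to evaluate each slot at its current price.

A weak bidder has effective value $0$ in the quiet state. In a busy state, every slot of positive rate has price at least her effective value $\theta$. So she cannot get positive utility.

A ladder bidder gets at most $a_0(w-1)\theta$ from any premium slot, and from any regular slot in a busy state. In the quiet state, a regular slot has some price $p\le\delta$ and rate $1/(1-p)$. Since $w\delta\ge1$, it gives her at most
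\[
\frac{w\delta-p}{1-p}=1+\frac{w\delta-1}{1-p}\le1+\frac{w\delta-1}{1-\delta}=a_0(w-1)\delta .
\]

\emph{Strong bidders}: Suppose a strong bidder bids $b$. In a busy state with $\theta>b$, she ranks below all ladder and weak bidders and gets no clicks.

If $b<4\delta$, she can therefore get clicks only in the quiet state. There, by Observation~\ref{obs:price}, a regular slot gives her at most $1$. Premium slot $t$ gives her at most
\[
a_t(1-r_t\delta)=a_0(w-1)\delta-a_t(w\delta-1)\le a_0(w-1)\delta-a_0(w\delta-1)=1 .
\]
So her expected utility is at most $1/e$.

Now let $b\ge4\delta$. We claim that whenever she gets clicks, her price is at least $\min\{1,b/(1+\delta)\}$. There are three cases.
\begin{itemize}
\item If $b>r_{L+1}\theta$, her price is at least $r_{L+1}\theta\ge1$.
\item If $r_1\theta<b\le r_{L+1}\theta$, some ladder bidder has a score in $[b/(1+\delta),b)$ and ranks below her.
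\item If $b\le r_1\theta$, the state is busy, because $r_1\delta<4\delta$. By Observation~\ref{obs:price} her price is at least $\theta\ge b/(1+\delta)$.
\end{itemize}
Thus a bid $b>1+\delta$ gives no positive utility. For $4\delta\le b\le1+\delta$ we have $b/(1+\delta)\ge b-\delta$, so her utility is at most
\[
(1+3\delta)(1-b+\delta)\le 1-b+4\delta .
\]
She gets clicks only if $\xi\le b-4\delta$. By \eqref{eq:xi}, this has probability at most $1/(e(1-b+4\delta))$. Her expected utility is again at most $1/e$, so the strategies form an equilibrium.

\emph{Welfare}: Placing the strong bidders in the regular slots shows that $\OPT\ge k$ in every state. The equilibrium has
\[
\E[\SW]\le(1+3\delta)\Big[(L+1)w+k\big(1/e+\E[\xi]+4\delta\big)\Big].
\]
Here $1/e+\E[\xi]=1-1/e$, and $L$ and $w$ depend only on $\delta$. Taking $\delta$ small and then $k$ large proves the theorem.
\end{proof}

\section{Upper bounds on the inefficiency of equilibria}

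We now show that the equilibria of Theorem \ref{thm:lower} are the worst possible. We state all the results first and prove them in the subsections that follow.

\begin{theorem}\label{thm:main}
The price of anarchy of GSP is exactly $e/(e-1)$, both for Bayes-Nash equilibria and for correlated equilibria.
\end{theorem}

The lower bound is Theorem \ref{thm:lower}. The upper bound is the case $\gamma=0$ of the next theorem.

\begin{theorem}\label{thm:greedy}
In any greedy mechanism, every correlated equilibrium with overbidding factor $\gamma$ satisfies
\[
\E[\OPT]\le\frac{1+\gamma}{1-e^{-(1+\gamma)}}\,\E[\SW].
\]
\end{theorem}

For coarse correlated equilibria we obtain a somewhat larger constant.

\begin{theorem}\label{thm:coarse}
Every coarse correlated equilibrium of GSP without overbidding satisfies
\[
\E[\OPT]\le\frac{1+1/e}{1-e^{-(1+1/e)}}\,\E[\SW],
\]
and the constant is less than $1.836$.
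\end{theorem}

Both proofs establish an inequality for every realization of $(\vc v,\vc q,\vc b)$ and then take expectations. If the relevant deviations gain at most $\eta$ per bidder, the resulting lower bounds on $\E[\SW]$ decrease by at most $n\eta$. Applied to the empirical distribution of repeated play, Theorem \ref{thm:greedy} therefore covers vanishing swap regret, and Theorem \ref{thm:coarse} covers vanishing external regret. In both cases the deviations that define regret may depend on the bidder's own value.

Both proofs use a parameter $\mu\in(0,1]$, together with
\[
z=1-e^{-1/\mu}\qquad\text{and}\qquad\lambda=\mu z .
\]
These satisfy
\begin{equation}\label{eq:mass}
\int_0^z\frac{\mu}{1-t}\,dt=1
\qquad\text{and}\qquad
\int_0^z\frac{\mu t}{1-t}\,dt=1-\lambda .
\end{equation}

\subsection{Charging externalities to excess allocations}

Fix the scores $\vc B$ and let $\vc x$ be the greedy allocation. Write $x_i(\tau)$ for the allocation of bidder $i$ when her score alone is changed to $\tau$. The following lemma refines, for greedy mechanisms, the bound on the sum of externalities in \cite{BLNP14}. Where that bound has the whole declared welfare, ours has only the part in excess of $\vc x^*$.

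\begin{lemma}\label{lem:ext}
For every feasible $\vc x^*$ and all $c_1,\dots,c_n\ge0$,
\[
\sum_i\int_{B_i}^{c_i}\big(x_i(\tau)-x_i\big)\,d\tau
\;\ge\;
\sum_i c_i\,(x_i^*-x_i)^+-\sum_i B_i\,(x_i-x_i^*)^+ .
\]
\end{lemma}

\begin{proof}
Fix $\tau>0$, and let
\[
S=\{i: B_i\ge\tau\}\qquad\text{and}\qquad A=\{i: c_i>\tau \text{ and } x_i^*>x_i\}.
\]
The set $S$ is a prefix of the ranking, so the greedy allocations in $S$ telescope to $x(S)=f(S)$.

Consider a bidder $i\notin S$. At score $B_i$ she ranks below all of $S$. At score $\tau$, everyone ranked above her belongs to $S$. Submodularity gives
\[
x_i(\tau)\ge f(i\mid S)\ge x_i .
\]
In particular, every term on the left of the next display is nonnegative, and we may keep only those with $i\in A\setminus S$:
\begin{align*}
\sum_{i:\,B_i<\tau<c_i}\big(x_i(\tau)-x_i\big)
&\ge\sum_{i\in A\setminus S}f(i\mid S)-x(A\setminus S)\\
&\ge f(A\cup S)-f(S)-x(A\setminus S)\\
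&\ge x^*(A\cup S)-x(A\cup S)\\
&\ge\sum_{i:\,c_i>\tau}(x_i^*-x_i)^+-\sum_{i:\,B_i\ge\tau}(x_i-x_i^*)^+ .
\end{align*}
The second inequality is submodularity. The third uses the feasibility of $\vc x^*$ and $f(S)=x(S)$. The last splits $A\cup S$ into $A$ and $S\setminus A$. Integrating over $\tau\in(0,\infty)$ gives the lemma.
\end{proof}

\subsection{Correlated equilibria of greedy mechanisms}

In this subsection $\mu=1/(1+\gamma)$, so that $\mu B_i\le V_i$.

We define a deviation for bidder $i$. If $v_i=0$, she keeps her bid. Otherwise let $y_i=b_i/v_i$. She switches to the bid $tv_i$, where $t$ has density $\mu/(1-t)$ on the interval $(y_i,z)$, and with the remaining probability she keeps $b_i$. If $y_i\ge z$, the interval is empty. By \eqref{eq:mass} the density has total mass at most $1$, so this is a valid randomized function of $(v_i,b_i)$.

For a fixed realization of $(\vc v,\vc q,\vc b)$, let $R_i$ be her expected gain from this deviation.

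\begin{lemma}\label{lem:up}
For every realization with overbidding factor $\gamma$ and every bidder $i$,
\[
x_iV_i+R_i\;\ge\;x_i\max\{\lambda V_i,\mu B_i\}+\mu\int_{B_i}^{zV_i}\big(x_i(\tau)-x_i\big)\,d\tau .
\]
\end{lemma}

\begin{proof}
If $V_i=0$, her score and her utility are zero with or without the deviation, so both sides vanish. Assume $V_i>0$, so that $B_i=y_iV_i$.

If $y_i\ge z$, then $R_i=0$ and the integral is zero. The claim follows from $\lambda\le1$ and $\mu B_i\le V_i$.

Now let $y_i<z$. By \eqref{eq:pay}, her current utility is at most $x_iV_i$, and her utility from the bid $tv_i$ is at least $(1-t)V_i\,x_i(tV_i)$.  Therefore
\begin{align*}
R_i&\ge\mu V_i\int_{y_i}^z\Big(x_i(tV_i)-\frac{x_i}{1-t}\Big)dt\\
&=\mu\int_{B_i}^{zV_i}\big(x_i(\tau)-x_i\big)\,d\tau-x_iV_i\int_{y_i}^z\frac{\mu t}{1-t}\,dt .
\end{align*}
By \eqref{eq:mass}, the last integral is at most $1-\lambda$. After adding $x_iV_i$ to both sides, at least $\lambda x_iV_i$ remains besides the first integral. Finally, $y_i<z$ implies $\mu B_i<\lambda V_i$, so the maximum in the statement equals $\lambda V_i$.
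\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:greedy}]
Fix a realization and an optimal allocation $\vc x^*$. Splitting $x_i=\min\{x_i,x_i^*\}+(x_i-x_i^*)^+$ gives
\[
x_i\max\{\lambda V_i,\mu B_i\}\ge\lambda V_i\min\{x_i,x_i^*\}+\mu B_i(x_i-x_i^*)^+ .
\]
Sum Lemma \ref{lem:up} over the bidders, and apply Lemma \ref{lem:ext} with $c_i=zV_i$. The terms $\mu B_i(x_i-x_i^*)^+$ cancel, and we obtain
\[
\SW+\sum_iR_i\;\ge\;\lambda\sum_iV_i\Big(\min\{x_i,x_i^*\}+(x_i^*-x_i)^+\Big)=\lambda\,\OPT .
\]
In a correlated equilibrium $\E[R_i]\le0$ for every $i$. Hence $\E[\SW]\ge\lambda\,\E[\OPT]$, where $\lambda=(1-e^{-(1+\gamma)})/(1+\gamma)$.
\end{proof}

\subsection{Coarse correlated equilibria of GSP}

In this subsection $\mu=e/(e+1)$. Then $\lambda>0.5448$, and
\begin{equation}\label{eq:const}
1-\mu/e=\mu\qquad\text{and}\qquad 2(1-\mu)\ge1-\lambda .
\end{equation}
Bidder $i$ now deviates to the bid $tv_i$, where $t$ has density $\mu/(1-t)$ on all of $[0,z]$. By \eqref{eq:mass} this is a probability distribution, and it does not depend on $b_i$. For a fixed realization, let $D_i$ be her expected utility after this deviation, and let $\Rev=\sum_i\pi_i$.

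\begin{lemma}\label{lem:coarse}
For every realization without overbidding, $\Rev+\sum_iD_i\ge\lambda\,\OPT$.
\end{lemma}

\begin{proof}
Rankings and prices do not depend on the rates, and neither does the optimal order of the bidders. So both sides are linear in $(\alpha_1,\dots,\alpha_n)$. This vector is a nonnegative combination, with coefficients $\alpha_k-\alpha_{k+1}$, of the vectors consisting of $k$ ones followed by zeros. We may therefore assume that $k$ slots have rate $1$ and the others have rate $0$.

Let $W$ be the set of the $k$ highest-ranked bidders, and let $O$ be a set of $k$ bidders with the highest effective values. Then
\[
\OPT=\sum_{i\in O}V_i\qquad\text{and}\qquad\Rev=T_2+\dots+T_{k+1}\ge(k-1)T_k+T_{k+1}.
\]
Put $\tau_i=T_{k+1}$ for $i\in W$, and $\tau_i=T_k$ for $i\notin W$. Any score above $\tau_i$ wins bidder $i$ one of the top $k$ slots, at a price no larger than that score. The deviation never yields negative utility, since it never overbids. Hence $D_i\ge0$ and
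\begin{equation}\label{eq:dev}
D_i\ge\int_0^z\mathbf 1[tV_i>\tau_i]\,(1-t)V_i\,\frac{\mu}{1-t}\,dt\ge\lambda V_i-\mu\tau_i .
\end{equation}

If $O$ intersects $W$, then $\sum_{i\in O}\tau_i\le(k-1)T_k+T_{k+1}\le\Rev$. Summing \eqref{eq:dev} over $O$ proves the lemma in this case.

Suppose instead that $O$ and $W$ are disjoint. Then \eqref{eq:dev} gives $\sum_{i\in O}D_i\ge\lambda\,\OPT-\mu kT_k$. Let $\ell$ be the bidder ranked $k$-th. She is not in $O$, and $V_\ell\ge T_k$ because she does not overbid. It suffices to show that
\[
\Rev+D_\ell\ge\mu kT_k .
\]

If $k\ge2$, then \eqref{eq:dev} and \eqref{eq:const} give
\[
\Rev+D_\ell\ge(k-1)T_k+T_{k+1}+\lambda T_k-\mu T_{k+1}\ge(k-1+\lambda)T_k\ge\mu kT_k .
\]

If $k=1$, then $\Rev=T_2$, and bidder $\ell$ pays $T_2$ whenever her deviation wins. If $V_\ell=T_2$, then $\Rev\ge T_1$ and we are done. Otherwise let $s=1-T_2/V_\ell\in(0,1]$. Her deviation can lose only if $t\le1-s$, which has probability at most $\mu\ln(1/s)$. Using $s\ln(1/s)\le1/e$ and \eqref{eq:const}, we get
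\[
\Rev+D_\ell\ge(1-s)V_\ell+sV_\ell\big(1-\mu\ln(1/s)\big)\ge(1-\mu/e)V_\ell\ge\mu T_1 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coarse}]
In a coarse correlated equilibrium, $\E[u_i]\ge\E[D_i]$ for every $i$. Since $\SW=\Rev+\sum_iu_i$, Lemma \ref{lem:coarse} gives $\E[\SW]\ge\lambda\,\E[\OPT]$. As $1/\mu=1+1/e$, the ratio $1/\lambda$ is the constant in the statement.
\end{proof}

\section{Conclusion}

When values and quality factors may be correlated, the worst Bayes-Nash equilibrium of GSP without overbidding obtains a $1-1/e$ fraction of the optimal welfare. This matches the guarantee of a single-item first price auction with correlated values. So the gap between bids and payments in GSP causes no additional loss in the worst case.

Three questions remain open. Our lower bound relies on a state shared by many bidders, so a smaller constant may hold when values and quality factors are independent across bidders. For coarse correlated equilibria under uncertainty, we have shown only that the price of anarchy lies between $e/(e-1)$ and $1.836$. Finally, for pure equilibria under full information, our results do not narrow the gap between $1.259$ and $1.282$ left by \cite{CKK15}.

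\end{document}
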